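\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\g}{\mathfrak g}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nn}{\mathfrak n}
\newcommand{\gen}{\mathbf g}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}
\title[Variance of arithmetic measures in rank two]
{The variance of arithmetic measures associated to periodic torus orbits in rank two}
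\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Equidistribution theorems for periodic torus orbits}

Let $G=\SL_3(\R)$, let $H$ be its diagonal subgroup, and let $X=\Gamma\backslash G$ be a compact quotient. The action of $H$ on $X$ is the rank two counterpart of the geodesic flow. We identify the Lie algebras of $G$ and $H$ with $M_3(\R)/\R$ and $\aaa=\R^3/\R$, and normalize the invariant measures on $G$, $H$ and $X$ by the quotients of Lebesgue measure. Write $(gF)(x)=F(xg)$. Smooth observables of mean zero have exponentially decaying correlations, and so
\begin{equation}
V(F_1,F_2)=\int_H\langle F_1,hF_2\rangle\,dh
\end{equation}
converges. This is the classical variance. It governs the fluctuations along a generic orbit \cite{BG}. The compact orbits of $H$ are also known to be equidistributed on average \cite{DL}.

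For arithmetic $\Gamma$ the compact orbits fall into packets attached to orders in number fields, and Linnik's problem is to understand the distribution of a single packet. In rank one the theory is well advanced. Duke \cite{Duke} proved that the measures $\mu_d$ on the closed geodesics of discriminant $d$ on the modular surface become equidistributed. Luo, Rudnick and Sarnak \cite{LRS} then determined the variance of $\mu_d/d^{1/4}$. On a cuspidal representation $\pi$ it is a constant multiple of $L(\frac12,\pi)$ times the symmetrized classical variance. Both results rest on formulas expressing the periods as Fourier coefficients of forms of half-integral weight, whose squares are values of $L$-functions.

Much less is known in higher rank. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV2} proved the equidistribution of packets for $\Gamma=\SL_3(\Z)$, and the preprint \cite{OA} treats larger prime degrees. These are qualitative statements. As is explained in \cite{ELMV2}, the periods of cusp forms are no longer expected to be given by $L$-functions, and they are controlled there only through measure rigidity. That method also needs Eisenstein series; for compact quotients, entropy bounds were obtained in \cite{ELMV1,Kh}. To our knowledge the true size of the periods has not been determined in any such higher rank setting. In this paper we determine it, together with the exact variance, for the compact quotients attached to cubic division algebras.

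\subsection{Cubic division algebras}

Let $D$ be a central division algebra of degree three over $\Q$, let $\Delta$ be the product of its ramified primes, and let $\OO$ be a maximal order. Identify $D\otimes\R$ with $M_3(\R)$, and take for $\Gamma$ the group of elements of $\OO$ of norm one.

We call a monic cubic $P\in\Z[t]$ {\em admissible} if it has three real roots and is irreducible modulo each $p\mid\Delta$. Polynomials are taken up to integer translation of the variable. We denote by $\theta$ the class of $t$ in the field $\Q[t]/P$, and also the point of the open Weyl chamber $\aaa^+\subset\aaa$ given by the roots $\theta_1<\theta_2<\theta_3$. Put $\disc(\theta)=\prod_{i<j}(\theta_i-\theta_j)^2$. If $A\in\OO$ has characteristic polynomial $P$ and $g^{-1}Ag=\operatorname{diag}(\theta_1,\theta_2,\theta_3)$, then $\Gamma gH$ is a compact orbit. Let $\mu_A$ be the measure on it induced by Haar measure on $H$.

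A {\em marked order} $(R,\theta)$ consists of an admissible $P$ and an order $R\supset\Z[\theta]$ such that $\theta$ is a primitive vector of $R/\Z$. The arithmetic measures that we study are
\begin{equation}
\mu_{R,\theta}=\sum_\iota\mu_{\iota(\theta)},
\end{equation}
where $\iota$ runs over the $\Gamma$-conjugacy classes of embeddings $R\to\OO$ for which $\iota(\theta)$ is primitive in $\OO/\Z$. For a maximal order $R$ the last condition is automatic, and $\theta$ serves only to number the real places. By the class number formula and the Brauer--Siegel theorem, $\mu_{R,\theta}$ has mass $\disc(R)^{1/2+o(1)}$.

We order the measures by the size of $\theta$. There are about $T^5$ admissible polynomials with $\theta$ of size $T$. In degree two this is exactly the ordering of \cite{LRS}, because a quadratic order of discriminant $d$ has only one marking up to sign, and $|\theta_1-\theta_2|=\sqrt d$.

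The normalizer of $\OO$ acts on $X$ through a finite group, with one factor $\Z/3\Z$ for each $p\mid\Delta$, and preserves every $\mu_{R,\theta}$. Let $F^{sym}$ be the average of $F$ over this group, and set $V^{sym}(F_1,F_2)=V(F_1^{sym},F_2^{sym})$.

\subsection{Results}

\begin{theorem}\label{thm 1}
There are $\delta>0$ and a hermitian form $B$ such that for all $F_1,F_2\in C^\infty(X)$ of mean zero and all $u\in C_c^\infty(\aaa^+)$,
\begin{multline*}
\sum_{(R,\theta)}u\Big(\frac\theta T\Big)\,
\frac{\mu_{R,\theta}(F_1)}{\disc(R)^{1/4}}\,
\frac{\overline{\mu_{R,\theta}(F_2)}}{\disc(R)^{1/4}}\\
=B(F_1,F_2)\,T^5\int_{\aaa^+}u(\theta)\disc(\theta)^{1/2}\,d\theta+O(T^{5-\delta}).
\end{multline*}
\end{theorem}

To describe the arithmetic variance $B$, decompose the functions of mean zero into irreducible subspaces for $G$ and the Hecke operators:
\begin{equation}\label{decomp}
L^2_0(X)=\bigoplus_\pi U_\pi .
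\end{equation}
Each $\pi$ corresponds to a cuspidal representation of $\GL_3$. Let $L(s,\pi)$ be its standard $L$-function, with the factors at $\infty$ and at $p\mid\Delta$ omitted.

\begin{theorem}\label{main thm}
The subspaces $U_\pi$ are mutually orthogonal for $B$ and for $V^{sym}$, and
$$
B|_{U_\pi}=c(\pi)\,|L(1,\pi)|^2\;V^{sym}|_{U_\pi}.
$$
Here $c(\pi)$ is the absolutely convergent Euler product \eqref{c pi}. It lies between two positive constants depending only on $D$.
\end{theorem}

Let $\mu_P=\mu_{\Z[\theta],\theta}$, the sum of the $\mu_A$ over all classes of primitive $A\in\OO$ with characteristic polynomial $P$. Theorem~\ref{thm 1} and Chebyshev's inequality give square-root cancellation in Linnik's problem for almost all $P$.

\begin{corollary}
Fix $F\in C^\infty(X)$, a compact set $\Omega\subset\aaa^+$ and $\epsilon>0$. For all but $O(T^{5-\epsilon})$ of the admissible $P$ with $\theta\in T\Omega$,
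$$
\Big|\frac{\mu_P(F)}{\mu_P(1)}-\frac1{\vol X}\int_XF\Big|\le\disc(P)^{-1/4+\epsilon}.
$$
\end{corollary}

\subsection{Remarks}

\subsubsection{}
The $L$-value has moved from the center of the critical strip to its edge, where it never vanishes \cite{JS}. Thus $B$ and $V^{sym}$ have the same null space. In rank one the arithmetic variance can vanish because a central value does.

\subsubsection{}
The form $V^{sym}$ is not zero, so $1/4$ is the correct exponent in Theorem~\ref{thm 1}. To see this, take a symmetrized non-negative bump of width $\epsilon$ and subtract its mean. The elements $h$ near the identity contribute $\gg\epsilon^{10}$ to $V$, while the negative contributions total $O(\epsilon^{16}\log^2\epsilon)$ by exponential mixing.

\subsubsection{}
Three natural problems are not solved here. The first is to order cubic orders by discriminant. The second is the ordering of closed geodesics by length, which was left open in \cite{LRS}. The third is the case $\Gamma=\SL_3(\Z)$, where singular matrices would contribute further terms in \S\ref{sec:poisson}.

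\subsubsection{}
The balanced lattices of \S\ref{sec:balanced} are modelled on Bhargava's balanced triples of ideals \cite{Bh}. They were suggested by the fact that the Moore--Tachikawa variety of three $3\times3$ matrices with a common characteristic polynomial is the closure of the minimal nilpotent orbit of $E_6$ \cite{MT,BFN}. The substitutions of \S\ref{sec:symmetry} imitate root subgroups of $E_6$. It was noted in \cite{ELMV2} that the periods are related to Fourier coefficients on $G_2$ \cite{GGS}, and our ordering is the one suggested by Rankin--Selberg theory on that group. The proofs use neither exceptional group. The identity \eqref{delta} is in the spirit of the delta symbol of \cite{DFI}.

\subsection{Plan of the paper}

The variance is a weighted count of pairs $A,A'\in\OO/\Z$ of size $T$ with the same characteristic polynomial. There are about $T^{11}$ of them, and the term we want has size $T^8$. We apply Poisson summation on the three-dimensional space of solutions of $Ax=xA'$. This replaces the count by sums over $x\ne0$, in which $A$ is subject only to linear conditions. We then apply Poisson summation in $A$. The zero frequency produces $|L(1,\pi)|^2V^{sym}$. The other frequencies are essentially bounded, and for each of them $x$ lies on a quadric in nine variables.

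Background is collected in \S\ref{sec:background}. In \S\ref{sec:balanced} we choose self-dual local weights for the first summation, and in \S\ref{sec:symmetry} we show that they behave well under the second. Both summations are carried out in \S\ref{sec:poisson}. They leave a term of size $T^9$, which is shown to vanish in \S\ref{sec:nine}. Imprimitive $A$ and $A'$ are estimated in \S\ref{sec:imprimitive}, and the theorems are proved in \S\ref{sec:proof}.

\section{Background on periods}\label{sec:background}

\subsection{Notation}

We write $\tr$ and $\det$ for the reduced trace and norm, $x^\#$ for the adjugate of $x$, and $x\times y=(x+y)^\#-x^\#-y^\#$. The form $\tr((x\times y)z)$ is symmetric, and
\begin{equation}\label{identities}
\begin{gathered}
\det(x+y)=\det x+\tr(x^\#y)+\tr(xy^\#)+\det y,\\
xyx=\tr(xy)x-x^\#\times y,\qquad
y^\#\times(y\times x)=\det(y)x+\tr(y^\#x)y .
\end{gathered}
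\end{equation}
Let $\psi$ be the standard character of $\Ad/\Q$. We give $D_v$ the self-dual measure for $\psi(\tr xy)$, and $\g_v=D_v/\Q_v$ the quotient measure. Thus $\OO_p$ has measure $p^{-3}$ for $p\mid\Delta$ and $1$ otherwise. The multiplicative measure $d^\times x$ gives $\OO_p^\times$ mass one, and is $3\,dg\,dt/|t|$ on $\GL_3(\R)=G\times\R^\times$. Put $G_p=D_p^\times/\Q_p^\times$ and $G_\infty=G$. By strong approximation $X=D^\times\backslash D^\times(\Ad)^1/\prod_p\OO_p^\times$, where the superscript means $|\det|=1$. The symbol $\|\cdot\|$ denotes a Sobolev or Schwartz norm of large fixed order.

\subsection{Orders and genera}\label{sec:orders}

Fix an admissible $P$. For an order $R\supset\Z[\theta]$ let $i(R)=[R:\Z[\theta]]$, and let $d(R)$ be the largest integer dividing $\theta$ in $R/\Z$. Both are prime to $\Delta$. Completing $\theta/d(R)$ to a basis of $R/\Z$ shows that $R/\Z[\theta]$ has elementary divisors $d(R)$ and $i(R)/d(R)$. If $d(R)=1$, every lattice between $\Z[\theta]$ and $R$ is an order. Counting lattices of rank two gives
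\begin{equation}\label{count orders}
\sum_{R\supset R_0}\frac1{[R:R_0]}\ll\disc(P)^\epsilon,\qquad
\#\{R':\Z[\theta]\subset R'\subset R\}\ll\disc(P)^\epsilon d(R),
\end{equation}
where $R_0$ may be any lattice between $\Z[\theta]$ and the maximal order.

Two elements of $\OO$ with characteristic polynomial $P$ lie in the same {\em genus} $\gen$ if they are conjugate under $\OO_p^\times$ for all $p\nmid\Delta$. Let $\mu_\gen$ be the sum of the $\mu_A$ over the classes in $\gen$. The order $R_\gen=R_A\cong\Q[A]\cap\OO$ depends only on the genus, and we abbreviate $i(R_\gen)$, $d(R_\gen)$ to $i(\gen)$, $d(\gen)$. The latter is also the largest integer $d(A)$ dividing $A$ in $\OO/\Z$.

At $p\nmid\Delta$ a genus is an isomorphism class of lattices $I$ in $\Q_p[\theta]$ with multiplier ring $R_p$. The algebra $R_p/p$ acts faithfully on the three-dimensional space $I/pI$. If its maximal ideals are principal, then $I/pI$ is free and $I\cong R_p$. Otherwise $R_p/p\cong\mathbb F_p[x,y]/(x,y)^2$, which happens exactly when $R_p=\Z_p+pR'$ for some order $R'$. Then $I/pI$ or its dual is cyclic, so $I$ is isomorphic to $R_p$ or to its dual. This classification goes back to Faddeev \cite{Fa}. In particular each order has $O(\disc(P)^\epsilon)$ genera.

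\subsection{Matrix coefficients}

For smooth $F_1,F_2$ of mean zero we have $\langle F_1,gF_2\rangle\ll\|F_1\|\|F_2\|\,|g|^{-c}$ with an absolute $c>0$. If they lie in distinct spaces $U_\pi$, then $\langle F_1,xF_2\rangle=0$ for all $x\in D^\times(\Ad)$. If both lie in $U_\pi$, then
$$
\langle F_1,xF_2\rangle=\prod_v\varphi_v(x_v),\qquad \varphi_\infty(x)=\langle F_1,xF_2\rangle ,
$$
where $\varphi_p$ is a character of $G_p/\OO_p^\times\cong\Z/3\Z$ for $p\mid\Delta$, and otherwise is the spherical function of the contragredient $\sigma$ of $\pi$.

By \cite{Ba}, $\sigma$ transfers to a cuspidal representation of $\GL_3$. Hence $L(s,\sigma)$ and $L_\infty(s,\sigma)L(s,\sigma)$ are entire \cite{GJ}, and in vertical strips $L(s,\sigma)$ is polynomially bounded in $s$ and in the infinitesimal character. The Satake parameters have modulus between $p^{-2/5}$ and $p^{2/5}$ \cite{LRS0}. We have $|\varphi_p|\le\varphi_p^+$, where $\varphi_p^+$ is the spherical function whose parameters are these moduli.

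For $\xi\in\GL_3(\Q_p)$ with elementary divisors $\xi_j$ put $\dd(\xi)=\prod_j\max(1,|\xi_j|)$ and $\nn(\xi)=\dd(\xi^{-1})$, so that $|\det\xi|=\dd/\nn$. Then
\begin{equation}\label{doubling}
\int\dd^{-s_1}\nn^{-s_2}\varphi_p\,d^\times\xi
=\frac{L_p(s_1-1,\pi)\,L_p(s_2-1,\sigma)}{\prod_{j=0}^2\zeta_p(s_1+s_2-j)},\qquad\Re s_1,\Re s_2>\tfrac75 .
\end{equation}
Indeed, integrate $\varphi_p(\alpha^{-1}\gamma)|\det\alpha|^{s_1}|\det\gamma|^{s_2}$ over integral $\alpha$ and $\gamma$. Integrating separately gives the numerator. Fixing $\xi=\alpha^{-1}\gamma$ first gives the left side times the denominator. The same formula for $\varphi_p^+$ shows that the convergence is absolute.

\section{Balanced lattices}\label{sec:balanced}

\subsection{Intertwining elements}

By a {\em pair} we mean two elements $A,A'$ of $D$ or $D_v$ with the same separable characteristic polynomial, taken up to adding the same scalar to both. The space
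$$
\II=\II(A,A')=\{x:Ax=xA'\}
$$
is free of rank one over the cubic algebra generated by $\theta$, where $\theta x=Ax$. It carries a volume form with $\vol(x,\theta x,\theta^2x)=\det x$ for all $x\in\II$. For $x\in\II$ and $y\in\II'=\II(A',A)$ the product $xy$ is a polynomial of degree at most two in $A$. Let $\langle x,y\rangle$ be the coefficient of $A^2$. This pairing is perfect and symmetric, $\theta$ is self-adjoint for it, and the two volume forms are dual up to sign. We use $\psi(\langle x,y\rangle)$ and these volume forms to define the Fourier transform from $\II$ to $\II'$. Over $\R$ it commutes with the simultaneous dilation of $A$, $A'$, $x$ and $y$.

Let $p\nmid\Delta$ and $A,A'\in\OO_p$. A lattice $\Lambda\subset\II$ is {\em balanced} if
$$
\vol\Lambda=1,\qquad\theta\Lambda\subset\Lambda,\qquad\Lambda\subset\OO_p,\qquad\Lambda^*\subset\OO_p ,
$$
where $\Lambda^*\subset\II'$ is the dual lattice. Let $\Psi_p(A,A',x)$ be the number of balanced lattices containing $x$, and put $\omega_p(A,A')=\Psi_p(A,A',0)$. Both are defined to be zero for pairs with no integral representative. Since $\Lambda^*$ is balanced whenever $\Lambda$ is,
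\begin{equation}\label{self dual}
\text{the Fourier transform of }\Psi_p(A,A',\cdot)\text{ is }\Psi_p(A',A,\cdot).
\end{equation}

\subsection{The number of balanced lattices}

Put $\omega=\prod_{p\nmid\Delta}\omega_p$.

\begin{lemma}\label{omega}
Let $A,A'\in\OO$ have admissible characteristic polynomial $P$, and let $R=R_A\cap R_{A'}$. If $p\nmid i(R)\Delta$, the only balanced lattice is $\II\cap\OO_p$. In general
\begin{equation}\label{omega bound}
\omega(A,A')\ll\disc(P)^\epsilon\,d(A)\,d(A')\,i(R)/d(R).
\end{equation}
If $d(A)=d(A')=1$, then
\begin{equation}\label{omega primitive}
\omega(A,A')=\sum_{\Z[\theta]\subset R'\subset R}i(R').
\end{equation}
\end{lemma}

\begin{proof}
The argument is local, and applies to any pair in $\OO_p$ with $p\nmid\Delta$. Let $L=\II\cap\OO_p$ and $L'=\II'\cap\OO_p$, and let $L^\circ$ be the dual of $L'$. Balanced lattices lie between $L^\circ$ and $L$. The map
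$$
\mathsf b(Z)=A^\#Z+AZA'+ZA'^\#-\tr(A^\#)Z
$$
takes values in $\II$ and satisfies $\langle\mathsf b(Z),y\rangle=\tr(Zy)$, as one checks after diagonalizing $A$ and $A'$. Hence $L^\circ=\mathsf b(\OO_p)$, and $L/L^\circ$ has the same elementary divisors $h_1\mid h_2\mid h_3$ as $\mathsf b$.

Regard $\mathsf b$ as an element of $\OO_p\otimes\OO_p$. Its image in $(\OO_p/\Z_p)^{\otimes2}$ is $A\otimes A'$, so $h_1\mid d(A)d(A')$. If $x\in L$ and $y\in L'$, then $xy$ and $yx$ are both integral, so they define an element of $R$. Therefore $h_3$ divides the exponent $i(R)/d(R)$ of $R/\Z_p[\theta]$. By Birkhoff's formula \cite{Bi}, $L/L^\circ$ has $O(h_1h_2)$ subgroups of each isomorphism type. This gives \eqref{omega bound}.

We claim next that $\vol L\ge i(R)$. Take an invertible $x\in L$ and a basis $1,\alpha,\alpha'$ of $R$. As $Rx$ has volume $i(R)|\det x|$, it is enough to show that $\det x$ divides $x\wedge\alpha x\wedge\alpha'x$ in $\bigwedge^3\OO_p$. We may assume that $x$ is diagonal with entries $x_1\mid x_2\mid x_3$, and that $\alpha_{11}=\alpha'_{11}=0$. Both $\alpha$ and $x^{-1}\alpha x$ are integral, so $x_{\max(i,j)}$ divides $(\alpha x)_{ij}$, and similarly for $\alpha'$. Thus $x_2x_3$ divides every coordinate of $\alpha x\wedge\alpha'x$, except possibly the three formed from the positions $12$, $21$, $22$. These three are also divisible by $x_2x_3$, by the entries $11$, $12$, $21$ of the relation $\alpha\alpha'=\alpha'\alpha$. The claim follows, and with it the first assertion of the lemma.

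Finally let $A,A'$ be primitive. Then $R/\Z_p[\theta]$ is cyclic of order $q=i(R)$, and after a translation we may assume that $\theta R\subset\Z_p[\theta]$. This forces $R=\Z_p[\theta]+\Z_p\theta^\#/q$, and it also gives $\theta L\subset L^\circ$. So $A$ and $A'$ have rank one modulo $q$, and so does $\mathsf b(Z)\equiv AZA'$. It follows that $(h_1,h_2,h_3)=(1,q,q)$. Now $\vol L\cdot\vol L'=[L:L^\circ]=q^2$, whence $\vol L=q$ by the claim. The balanced lattices therefore correspond to the subgroups of order $q$ in $(\Z/q\Z)^2$, of which there are $\sum_{q'\mid q}q'$.
\end{proof}

\section{Symmetry considerations}\label{sec:symmetry}

In this section $p\nmid\Delta$. Let $d_1,d_2$ be squarefree and prime to $\Delta$, and put $m=d_1d_2$. Let $\eta_p(A,A')$ be the indicator of the conditions $d_1\mid A$ and $d_2\mid A'$ in $\OO_p/\Z_p$. We study the Fourier transform of $\eta_p\Psi_p$ in the variable $A$.

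\subsection{Coordinates}

Let $x\in\II(A,A')$ be invertible. A balanced lattice in which $x$ is primitive has a basis $x_1=x,x_2,x_3$ in which, for some $r\in\Z_p$,
\begin{equation}\label{hessenberg}
\theta-r=\begin{pmatrix}\alpha&\rho&\tau\\ a&\beta&\gamma\\0&b&0\end{pmatrix},
\qquad a\in\{1,p,p^2,\dots\},\quad a^2b=\det x .
\end{equation}
The number $a$ depends only on the lattice and on $x$. If $\Psi_{p,a}(A,x)$ counts the lattices with a given $a$, then
\begin{equation}\label{sum ea}
\Psi_p(A,x^{-1}Ax,x)=\sum_{e,a\in\{1,p,\dots\}}\Psi_{p,a}(A,x/e).
\end{equation}

Subtract $r$ from $A$ and $A'$, put $y=ax^{-1}A$, and let $y_1,y_2,y_3$ be the dual basis. Everything is then determined by $(a,x,y,\alpha,\gamma)$:
\begin{equation}\label{coordinates}
\begin{aligned}
A&=xy/a, & A'&=yx/a, & b&=\det x/a^2,\\
x_1&=x, & ax_2&=(A-\alpha)x, & ax_3&=y^\#+\gamma x,\\
ay_3&=x^\#, & y_2&=y, & ay_1&=y(A-\beta)-\gamma y_3,\\
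\beta&=\tr A-\alpha,\quad & a\rho&=\alpha\beta-b\gamma-\tr A^\#,\quad & a\tau&=\alpha\gamma+\det y/a .
\end{aligned}
\end{equation}
The last row says that \eqref{hessenberg} has the characteristic polynomial of $A$. The formula for $y_3$ holds because the products $x_jx^\#/a$ are polynomials in $A$ of degrees $0,1,2$, the last one monic. The formulas for $x_2$, $y_2$, $y_1$ are read off from \eqref{hessenberg} and its transpose. The formula for $x_3$ follows from $x_3y=\gamma(A-\alpha)+a\tau$, which is the Cayley--Hamilton theorem.

Conversely, every $(r,\alpha,\gamma)\in\Q_p^3$ defines in this way a basis of a lattice of volume one. Let $\Phi(a,x,y,\alpha,\gamma)$ be $1$ if $A$, $A'$, all the $x_j$ and $y_j$, and the entries of \eqref{hessenberg} are integral, and $0$ otherwise. This is a locally constant function, defined also for singular $x$.

The basis of a given lattice is unique up to an integral unipotent upper triangular substitution. Under these substitutions $r$ runs through a class modulo $b$, and for each $r$ the point $(\alpha,\gamma)$ runs through a set of measure $|a|^2$. Hence
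\begin{equation}\label{Psi integral}
\Psi_{p,a}(A,x)=|\det x|^{-1}\int\Phi\big(a,x,ax^{-1}(A-r),\alpha,\gamma\big)\,dr\,d\alpha\,d\gamma .
\end{equation}
For the same reason $\int\Phi\,d\alpha\,d\gamma$ is invariant under translation of $y$ by $\Z_py_3$. By continuity this remains true for singular $x$.

\begin{lemma}\label{symmetries}
For $n\in\OO_p$ the function $\Phi$ is invariant under each of
$$
\mathrm{(I)}\quad x\mapsto x+an,\qquad\qquad
\mathrm{(II)}\quad y\mapsto y+an,\quad\alpha\mapsto\alpha+\tr(xn).
$$
For $n\in m\OO_p$ so is $\eta_p\Phi$.
\end{lemma}

\begin{proof}
By \eqref{identities} we have $ax_2=\beta x-y_3\times y$ and $ay_1=\alpha y-\gamma y_3-(y^\#\times x)/a$. Using these one finds the following increments.
$$
\begin{array}{c|c|c}
&\mathrm{(I)}&\mathrm{(II)}\\ \hline
A,\ A'&ny,\ yn&xn,\ nx\\
\beta&\tr(ny)&0\\
b&\tr(y_3n+xn^\#)+a\det n&0\\
x_2&(A-\alpha)n+nA'+nyn&-y_3\times n\\
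x_3&\gamma n&y\times n+an^\#\\
y_1&-x_3\times n-\gamma n^\#&n(A-\beta)+A'n+nxn\\
y_3&x\times n+an^\#&0\\
\rho&\tr(y_1n-x_3n^\#)-\gamma\det n&\tr(x_2n-y_3n^\#)\\
\tau&0&\tr(x_3n+yn^\#)+a\det n
\end{array}
$$
They are all integral when $\Phi=1$, and replacing $n$ by $-n$ inverts either substitution.
\end{proof}

\subsection{The Fourier coefficients}

For $x,M\in D_p$ put
$$
\kappa_{p,a}(x,M)=a^9\int\eta_p\Phi\;\psi\big(\tr(yM)/a\big)\,dy\,d\alpha\,d\gamma .
$$
If $x$ is invertible and $\tr(x^\#M)=0$, the substitution $A-r=xy/a$ in \eqref{Psi integral} gives
\begin{equation}\label{kappa is FT}
\int_{\g_p}\eta_p\Psi_{p,a}(A,x)\,\psi(\tr(x^{-1}AM))\,dA=|\det x|^2\,\kappa_{p,a}(x,M).
\end{equation}
For $a=1$ we have $|\kappa_{p,1}|\le1$, and if also $p\nmid m$ then $\kappa_{p,1}$ is the indicator of $\OO_p\times\OO_p$.

\begin{proposition}\label{kappa}
i) The function $\kappa_{p,a}(x,M)$ is periodic in $x$ modulo $am\OO_p$.

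ii) It vanishes unless $x\in\OO_p$, $mM\in\OO_p$ and $2\det(mM)\,x\in a\OO_p$.

iii) If $a'\mid a$ and $x\in a'\OO_p$, then $\kappa_{p,a}(x,M)\ll a^{9/2}(a/a')^4$, with an absolute implied constant.
\end{proposition}

\begin{proof}
Part (i) follows from (I), and the condition $mM\in\OO_p$ from (II). Invariance under translation by $\Z_py_3$ shows that $\tr(x^\#M)\in a^2\Z_p$ on the support. Applying this to $x$ and to all $x+amn$ gives $x\times mM\in a\OO_p$. Now (ii) follows from the last identity in \eqref{identities}, since $\tr((x\times M)M)=2\tr(M^\#x)$.

In (iii), the integrality of $x_3$ forces $y^\#\equiv0\bmod a'$. Let $a'=p^k$. For $j<k/2$, the $y$ of content $p^j$ with this property have measure $O(p^{-9j-4(k-2j)})$, and the remaining ones have measure at most $p^{-9k/2}$. The total is $O(a'^{-4})$. Given $y$ and $\gamma$, the integrality of $\rho$ is a monic quadratic congruence for $\alpha$ modulo $a$, whose solutions have measure at most $2a^{-1/2}$.
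\end{proof}

\subsection{The zero frequency}

Put $v(a,x)=\int_{\g_p}\Psi_{p,a}(A,x)\,dA$.

\begin{lemma}\label{volume}
Let $\xi=x/a$. Then $v(a,x)=0$ unless $c=a/\dd(\xi)$ is an integer, and in that case
$$
v(a,x)=v_c\,\dd(\xi)^{-2}\nn(\xi)^{-2},\qquad\text{where}\quad v_1=1,\quad 0\le v_c\ll c^{-3/2}.
$$
\end{lemma}

\begin{proof}
Take $m=1$. The number $c$ is the content of the vector $(a,x,y_3,b)=a(1,\xi,\xi^\#,\det\xi)$, and $|b|^{-1}=c\,\nn(\xi)$. Consider $|ab|^{-2}v(a,x)=|a|^2\kappa_{p,a}(x,0)$. By Proposition~\ref{kappa} it is unchanged by $\xi\mapsto\xi+n$ with $n\in\OO_p$. It is also unchanged by $(a,\xi)\mapsto(|b|^{-1},\xi^{-1})$, because passing to the dual lattice, with basis $y_3,y_2,y_1$, interchanges $(a,x)$ and $(b,y_3)$. Both moves preserve $c$.

We may assume that $\xi$ is diagonal. The first move turns its integral entries into units, the second then makes $\xi$ integral, and the first makes $\xi=1$. This proves the formula with $v_c=v(c,c)=c^{-6}\kappa_{p,c}(c,0)$. The bound is Proposition~\ref{kappa}(iii).
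\end{proof}

\begin{lemma}\label{local zeta}
We have
\begin{multline*}
\int_{D_p^\times}\int_{\g_p}(\eta_p\Psi_p)(A,x^{-1}Ax,x)\,\varphi_p(x)|\det x|^s\,dA\,d^\times x\\
=\zeta_p(3s)L_p(1+s,\sigma)L_p(1+2s,\pi)E_p(s),
\end{multline*}
where $E_p$ is holomorphic and $O(1)$ for $\Re s\ge-1/10$. In this region $E_p(s)=1+O(p^{-6/5})$ if $p\nmid m$, while $E_p(0)\ll p^{-6/5}$ if $p\mid m$. The implied constants are absolute, and
\begin{equation}\label{Ep0}
|L_p(1,\pi)|^2E_p(0)=\int_{G_p}\int_{\g_p}(\eta_p\omega_p)(A,x^{-1}Ax)\,\varphi_p(x)\,dA\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The sum over $e$ in \eqref{sum ea} produces $\zeta_p(3s)$. For $p\nmid m$, Lemma~\ref{volume} shows that the remaining factor is
\begin{equation}\label{Z1}
\sum_cv_c\,c^{-3s}\int\dd^{-2-2s}\nn^{-2-s}\varphi_p\,d^\times\xi ,
\end{equation}
which is evaluated by \eqref{doubling}. For $p\mid m$ it is majorized by \eqref{Z1} with $\varphi_p^+$ and $\Re s$. At $s=0$ we obtain \eqref{Ep0}, since exactly one of the vectors $p^kx$ is primitive in any given lattice.

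Let $p\mid m$ and $s=0$. The terms with $c>1$ contribute $O(p^{-3/2})$. Those with $c=1$ and $\dd\nn\ge p^2$ contribute $O(p^{-6/5})$, by \eqref{doubling} for $\varphi^+_p$. The other $\xi$ have measure $O(p^2)$. For them $\Psi_{p,a}\le p^2$ by \eqref{Psi integral}, and $\eta_p$ confines $A$ to a set of measure at most $p^{-8}$.
\end{proof}

\section{Poisson summation}\label{sec:poisson}

\subsection{Summation over intertwining elements}

Let $S$ consist of $\infty$ and the primes dividing $\Delta$. A {\em test function} is a product $f=\prod_vf_v$ of functions of a pair $(A,A')$ and of $x\in\II(A,A')$, of the following kind. For $p\notin S$ we take $f_p=\eta_p\Psi_p$. For $v\in S$ the function $f_v$ is smooth, compactly supported in the pair, and Schwartz in $x$. We require $f_\infty$ to be supported on pairs with real eigenvalues, and $f_p$ for $p\mid\Delta$ to be invariant under $(A,A',x)\mapsto(g^{-1}Ag,h^{-1}A'h,g^{-1}xh)$ for $g,h\in\OO_p^\times$. By \eqref{self dual}, the Fourier transform $\hat f$ in $x$ is again a test function, with $d_1$ and $d_2$ interchanged.

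A {\em weight} is a function of pairs of the form $w=f|_{x=0}$. A subscript $T$ means that all archimedean arguments are divided by $T$. Let $F_1\in U_{\pi_1}$ and $F_2\in U_{\pi_2}$ be smooth, and define
\begin{align*}
\mathcal E(w)&=\iint_{X\times X}F_1(g)\overline{F_2(h)}\sum_{(A,A')}w_T(g^{-1}Ag,h^{-1}A'h)\,dg\,dh,\\
\mathcal S(f)&=\iint_{X\times X}F_1(g)\overline{F_2(h)}\sum_{(A,A')}\ \sum_{0\ne x\in\II}f_T(g^{-1}Ag,h^{-1}A'h,g^{-1}xh)\,dg\,dh ,
\end{align*}
where the sums are over rational points. Poisson summation on each $\II(A,A')$ gives
\begin{equation}\label{delta}
\mathcal E(f|_{x=0})+\mathcal S(f)=\mathcal E\Big(\int f\,dx\Big)+\mathcal S^*(\hat f),
\end{equation}
where the star means that $(F_1,F_2)$ is replaced by $(\overline{F_2},\overline{F_1})$.

Put
$$
\mathcal B_v(w)=\int_{G_v}\int_{\g_v}w_v(A,x^{-1}Ax)\varphi_v(x)\,dA\,dx .
$$
Let $\mathcal B(w)=0$ if $\pi_1\ne\pi_2$, and for $\pi_1=\pi_2=\pi$ let
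\begin{equation}\label{def B}
\mathcal B(w)=|L(1,\pi)|^2\prod_{v\in S}\mathcal B_v(w)\prod_{p\notin S}E_p(0).
\end{equation}

\begin{proposition}\label{x sum}
There is an absolute $\delta_0>0$ such that for $T\ge1$,
$$
\mathcal S(f)=\big(C_0(f)+C_1(f)\big)T^9-\mathcal B(f|_{x=0})\,T^8+O\big(m^{O(1)}\|F_1\|\|F_2\|\,T^{8-\delta_0}\big).
$$
The coefficients $C_0$, $C_1$ are given by \eqref{C0} and \eqref{C1}. The implied constant depends only on the $f_v$ with $v\in S$.
\end{proposition}

The proof occupies the rest of this section. Since $D$ is a division algebra, the sum in $\mathcal S(f)$ runs over $x\in D^\times$ and $A\in D/\Q$, with $A'=x^{-1}Ax$. Let $Q_M(x)=\tr(x^\#M)$, and for invertible $x$ with $Q_M(x)=0$ put
$$
\kappa_v(x,M)=|\det x|_v^{-2}\int_{\g_v}f_v(A,x^{-1}Ax,x)\,\psi(\tr(x^{-1}AM))\,dA .
$$
Poisson summation in $A$ and the product formula turn the sum into
\begin{equation}\label{dual sum}
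T^2\sum_{M\in D}\ \sum_{\substack{x\in D^\times\\Q_M(x)=0}}\kappa_\infty\Big(\frac{g^{-1}xh}T,g^{-1}Mh\Big)\prod_p\kappa_p(x,M).
\end{equation}

\subsection{The term $M=0$}

This vanishes unless $\pi_1=\pi_2=\pi$. Put $k_v(x)=|\det x|_v^2\kappa_v(x,0)$. After unfolding and Mellin inversion, its contribution to $\mathcal S(f)$ is
$$
\frac{T^8}{2\pi i}\int_{\Re s=2}T^{3s}Z(s)\,ds,\qquad Z=\prod_vZ_v,\quad Z_v(s)=\int_{D_v^\times}k_v\varphi_v|\det x|^s\,d^\times x .
$$
The factors outside $S$ are given by Lemma~\ref{local zeta}. For $p\mid\Delta$ the group $G_p$ is compact, and $Z_p(s)/\zeta_p(3s)$ is a Laurent polynomial in $p^{-s}$ whose value at $0$ is $\mathcal B_p(f|_{x=0})$. At the real place
$$
Z_\infty(s)=3\int_G\varphi_\infty(x)|x|^{-3s}\int_\R k_\infty(tx/|x|)\,|t|^{3s-1}\,dt\,dx .
$$
The function of $t$ here is Schwartz uniformly in $x$, and it vanishes unless $x\in\mathcal KH\mathcal K$ for a fixed compact set $\mathcal K$. By the decay of $\varphi_\infty$, the function $Z_\infty$ continues to $\Re s\ge-\delta_0$ and decays rapidly on vertical lines. Its only pole is a simple one at $0$, with residue $2\mathcal B_\infty(f|_{x=0})$.

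Thus $Z(s)$ is $Z_\infty(s)\zeta(3s)L(1+s,\sigma)L(1+2s,\pi)$ times a holomorphic function which is $O(m)$ for $-\delta_0\le\Re s\le2$. Move the contour to $\Re s=-\delta_0$. As $\zeta(0)=-\frac12$, the pole at $0$ gives $-\mathcal B(f|_{x=0})T^8$. The pole at $1/3$ gives $C_0(f)T^9$, where
\begin{equation}\label{C0}
C_0(f)=\operatorname*{Res}_{s=1/3}Z(s).
\end{equation}
The remaining integral is an acceptable error, since the polynomial dependence of the $L$-functions on $\pi$ is absorbed by the Sobolev norms.

\subsection{Sums over a quadric}

A non-zero $M\in D$ is invertible, so by \eqref{identities} the quadratic form $Q_M$ is non-degenerate.

\begin{lemma}\label{arch}
For $M\in\GL_3(\R)$ the function $\kappa_\infty(\cdot,M)$ extends to a Schwartz function on $M_3(\R)$ vanishing at $0$, and for every $k$,
$$
\|\kappa_\infty(\cdot,M)\|\ll_k(1+|M|)^{-k}(1+|\det M|^{-1})^{O(1)}.
$$
\end{lemma}

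\begin{proof}
Let $(\,,)$ be the Euclidean inner product on $M_3(\R)$, and fix $\chi\in C_c^\infty(\R)$ of integral one. For $x^\#\ne0$ put $\nu=|x^\#|/|x|$, which is comparable to the second singular value of $x$. Substituting $A=xz$ shows that on the quadric
\begin{equation}\label{extension}
\kappa_\infty(x,M)=\nu|x^\#|\int_{M_3(\R)}f_\infty(xz,zx,x)\,\chi\Big(\frac{\nu\,(z,x^\#)}{|x^\#|}\Big)\psi(\tr zM)\,dz ,
\end{equation}
because $z\mapsto z+rx^\#$ changes $A$ by the scalar $r\det x$. We take \eqref{extension} as the definition for all $x$ with $x^\#\ne0$.

Choose orthonormal bases in which $x$ is diagonal with $|x_1|\ge|x_2|\ge|x_3|$. On the support $xz$ and $zx$ are bounded modulo scalars, and together with the cutoff this gives $|z|\ll1/\nu$. Hence each derivative in $x$ costs a factor $O(1+1/\nu)$. A derivative in $z_{ij}$ costs $O(|x|)$, and only $O(\nu)$ if $i,j\ge2$. Some entry $M_{ji}$ with $i,j\ge2$ is $\gg|\det M|/|M|^2$. Integration by parts therefore gains any power of $|x|/|M|$, or any power of $\nu|M|^2/|\det M|$. As $f_\infty$ decays rapidly in $x$, the bounds follow. They also show that \eqref{extension} extends smoothly by zero across $x^\#=0$.
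\end{proof}

We need the classical circle method with polynomial uniformity. For a function $W$ on $\Q_v^9$, or on a product of such spaces, write $\sigma_Q(W)=\int_{Q=0}W\,|d\xi/dQ|$ for the usual local density.

\begin{lemma}\label{quadric}
Let $Q$ be a non-degenerate integral quadratic form in nine variables with coefficients at most $N$ in absolute value. Let $\gamma$ be a function on $\Z^9$ with $|\gamma|\le1$, periodic with period at most $N$, and let $W$ be a Schwartz function with $W(0)=0$. Then for $Y>0$,
$$
\sum_{Q(\xi)=0}\gamma(\xi)W(\xi/Y)=Y^7\sigma_Q(W)\sigma_Q(\gamma)+O\big(N^{O(1)}\|W\|\min(Y^5,Y^7)\big),
$$
and $\sigma_Q(W)\sigma_Q(\gamma)\ll N^{O(1)}\|W\|$.
\end{lemma}

\begin{proof}
The last bound follows from the standard estimates for Gauss sums and Fresnel integrals, so we may assume $Y\ge(2N)^{100}$. The sum is $\int_0^1\Sigma(t)\,dt$, where $\Sigma(t)=\sum_\xi\gamma(\xi)W(\xi/Y)e^{2\pi itQ(\xi)}$. Write $t=b/q+\beta$ with $(b,q)=1$, $q\le Y$ and $|\beta|\le1/(qY)$, and put $h=q(1+Y^2|\beta|)$. Weyl differencing gives $\Sigma(t)\ll N^{O(1)}\|W\|Y^{9+\epsilon}h^{-9/2}$. For $h\le Y^{9/10}$, Poisson summation in residue classes leaves only the zero frequency, up to a negligible error. The zero frequency obeys the same bound as $\Sigma(t)$ for all $q$ and $\beta$, and its complete sum and integral is the main term. In both expressions the range $h>Y^{9/10}$ contributes $O(N^{O(1)}\|W\|Y^{7-9/4+\epsilon})$.
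\end{proof}

\subsection{The terms $M\ne0$}

For $p\mid\Delta$, conjugation by $D_p^\times$ is bounded. So $\kappa_p(x,M)$ vanishes unless $x$ and $Mx^{-1}$ lie in fixed compact sets, and it is $O(|\det M|_p^{-2})$. It takes the same value at two points $x,x'$ of the quadric when $x^{-1}x'$ lies in a fixed neighbourhood of $1$. At the other primes, \eqref{sum ea} and \eqref{kappa is FT} give
$$
\prod_{p\nmid\Delta}\kappa_p(x,M)=\sum_{e,a}e^6\prod_{p\nmid\Delta}\kappa_{p,a_p}(x/e,M/e),
$$
where $e$ and $a=\prod a_p$ now run over the positive integers prime to $\Delta$. By Proposition~\ref{kappa}, only terms with $c_0mM\in e\OO$ occur, where $c_0$ is a fixed integer.

Fix $M$, $e$ and $a$, and let $g,h$ lie in a compact fundamental domain. By Proposition~\ref{kappa} there is a positive integer $N\ll(m(1+|M|))^{O(1)}$, independent of $a$, with the following properties. The product of the finite factors is supported on $x=a\xi/N$ with $\xi\in\OO$. As a function of $\xi$ it has period $N^{O(1)}$ and size $O(a^{9/2+\epsilon}N^{O(1)})$.

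We may therefore apply Lemmas~\ref{arch} and~\ref{quadric} with $Y=NT/a$. Since
$$
\sum_{a\ge1}a^{9/2+\epsilon}\min\big((T/a)^5,(T/a)^7\big)\ll T^{11/2+\epsilon},
$$
and since $\kappa_\infty$ decays rapidly in $M$, the errors contribute $O(m^{O(1)}T^{15/2+\epsilon})$ to \eqref{dual sum}. The main terms converge absolutely. They add up to $T^9\sum_{M\ne0}\Sing(g^{-1}Mh)$, where
$$
\Sing=\prod_v\Sing_v,\qquad\Sing_v(M)=\int_{Q_M(x)=0}\kappa_v(x,M)\,\Big|\frac{dx}{dQ_M}\Big| .
$$
Unfolding the integral over $X\times X$ gives $C_1(f)T^9$, with
\begin{equation}\label{C1}
C_1(f)=\int_{D^\times(\Ad)^1}\Sing(M)\,\langle F_1,MF_2\rangle\,d^\times M .
\end{equation}
This proves Proposition~\ref{x sum}.

\section{The term of order $T^9$}\label{sec:nine}

\begin{proposition}\label{E asymptotic}
For every weight $w$ and all $T\ge1$,
$$
\mathcal E(w)=\mathcal B(w)T^8+O\big(m^{O(1)}\|F_1\|\|F_2\|\,T^{8-\delta_0}\big).
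$$
\end{proposition}

Choose $f$ with $f|_{x=0}=w$ and $\int f_\infty\,dx=0$. Then \eqref{delta} and Proposition~\ref{x sum} give the stated formula with an additional term $CT^9$. We must show that $C=0$. This is clear if $\pi_1\ne\pi_2$. As $C$ depends continuously on $F_1$ and $F_2$, we may assume that they are $\mathrm{SO}(3)$-finite vectors in the same $U_\pi$. No uniformity in $m$ is needed in this section.

\subsection{A Mellin transform}

Make a second choice of $f$, with $\int f\,dx=w$ and with $f_v$, for $v\in S$, supported on a compact set on which $x$ is invertible. Let $f^\lambda$ be obtained from $f$ by replacing $x$ by $x/\lambda$ at the real place. Its Fourier transform is $\lambda^3(\hat f)^{1/\lambda}$. Passing from $f$ to $f^\lambda$ multiplies $C_0$ by $\lambda$, and replaces $\Sing_\infty(M)$ by $\Sing_\infty(M/\lambda)$. By Lemma~\ref{arch}, $C_1(f^\lambda)$ decays rapidly as $\lambda\to0$, and the same is true for $\hat f$. Comparing the coefficients of $T^9$ in \eqref{delta} for $f^\lambda$, we find
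$$
C_1(f^\lambda)=C\lambda^3+O(\lambda^2),\qquad\lambda\to\infty .
$$
Hence $\mathcal Z(s)=3\int_0^\infty C_1(f^\lambda)\lambda^{-3s-1}d\lambda$ continues to $\Re s>2/3$, and its residue at $s=1$ is $C$. The bounds of \S\ref{sec:poisson} are polynomial in $M$, so for large $\Re s$ we have
$$
\mathcal Z(s)=\prod_v\mathcal Z_v(s),\qquad\mathcal Z_v(s)=\int_{D_v^\times}\Sing_v(M)\varphi_v(M)|\det M|^s\,d^\times M .
$$
We shall show that this product is holomorphic at $s=1$.

\subsection{The local densities}

Put $J_v(z)=\int_{D_v}f_v(xz,zx,x)\,dx$. On $D_v^\times$, the function $\Sing_v$ is the Fourier transform of $J_v$ in the sense of distributions. Indeed, let $\phi\in C_c^\infty(D_v^\times)$. For fixed invertible $x$, integrating first along $x^\#$ gives
$$
\int f_v(xz,zx,x)\hat\phi(z)\,dz=\int_{\tr(x^\#M)=0}\kappa_v(x,M)\phi(M)\Big|\frac{dM}{d\tr(x^\#M)}\Big| ,
$$
and we integrate this over $x$.

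\begin{lemma}\label{J}
Let $p\nmid\Delta$. Then $J_p$ is periodic modulo $m\OO_p$, and
$$
0\le J_p(z)\le\Big(\sum_c\frac{v_c}c\Big)\sum_{j\ge0}p^{-8j}\,\dd(p^jz)^{-5},
$$
with equality on the right if $p\nmid m$.
\end{lemma}

\begin{proof}
The periodicity follows from (II) in Lemma~\ref{symmetries}. It remains to prove equality for $m=1$ and invertible $z$. Substituting $x=(A-r)z^{-1}$ gives
$$
J_p(z)=|\det z|^{-3}\int_{\g_p}\sum_\Lambda\operatorname{meas}\{r:(\theta-r)z^{-1}\in\Lambda\}\,dA ,
$$
where $\Lambda$ runs over the balanced lattices of $(A,zAz^{-1})$. Write $z^{-1}=ex_1$ with $e\in p^\Z$ and $x_1$ primitive in $\Lambda$. By \eqref{hessenberg} the measure equals $e$ if $ea=p^j$ with $j\ge0$, and is zero otherwise. Now apply Lemma~\ref{volume} with $\xi=(p^jz)^{-1}$ and $a=c\,\dd(\xi)$. The term indexed by $j$ and $c$ is
$$
|\det z|^{-3}p^j\,\frac{v_c}c\,\dd(\xi)^{-3}\nn(\xi)^{-2}=p^{-8j}\,\frac{v_c}c\,\nn(\xi)^{-5}.\qedhere
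$$
\end{proof}

\subsection{Proof of Proposition~\ref{E asymptotic}}

Let $p\nmid\Delta$. The local functional equation of \cite{GJ} states that for a Schwartz function $\phi$,
\begin{equation}\label{local FE}
\frac{\int\hat\phi(M)\varphi_p(M)|\det M|^s\,d^\times M}{L_p(s-1,\sigma)}
=\frac{\int\phi(z)\varphi_p(z^{-1})|\det z|^{3-s}\,d^\times z}{L_p(2-s,\pi)},
\end{equation}
both sides being Laurent polynomials in $p^{-s}$. Take for $\phi$ the restriction of $J_p$ to $p^{-k}\OO_p$ and let $k\to\infty$. By Lemma~\ref{J} and \eqref{doubling}, the right side converges uniformly on $\Re s=1/2$. The negative powers of $p^{-s}$ which occur are bounded, because $\hat\phi$ is supported in $m^{-1}\OO_p$. By the maximum principle the convergence is therefore locally uniform in $\Re s\ge1/2$. The left side tends coefficientwise to $\mathcal Z_p(s)/L_p(s-1,\sigma)$, so this quotient is holomorphic for $\Re s>1/2$. For $p\nmid m$, \eqref{doubling} evaluates it:
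$$
\frac{\mathcal Z_p(s)}{L_p(s-1,\sigma)}=\frac{\sum_cv_c/c}{\zeta_p(3)\zeta_p(4)\zeta_p(5)}\,\zeta_p(3s-1)\,L_p(1+s,\sigma).
$$
The product of these factors converges absolutely for $\Re s>2/3$.

Let $p\mid\Delta$. Here $x$ stays in a compact subset of $D_p^\times$, so $\kappa_p(x,M)=\kappa_p(x,0)$ for small $M$. Thus $\Sing_p(pM)=p\,\Sing_p(M)$ for small $M$, and $\mathcal Z_p(s)$ converges for $\Re s>1/3$.

At the real place $J_\infty$ is smooth. For $|z|\asymp1$ and large $t$ we have
$$
J_\infty(tz)=t^{-8}|\det z|^{-3}\int_{\g_\infty}\int_\R f_\infty\big(A,zAz^{-1},(r+A/t)z^{-1}\big)\,dr\,dA ,
$$
and this is supported on a compact set of invertible $z$. A dyadic partition of unity therefore gives $J_\infty(z)=\sum_{j\ge0}2^{-8j}\phi_j(2^{-j}z)$, with the $\phi_j$ bounded in the Schwartz space. Hence
$$
\mathcal Z_\infty(s)=\sum_{j\ge0}2^{j(1-3s)}\int\hat\phi_j(M)\varphi_\infty(M)|\det M|^s\,d^\times M .
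$$
Each integral divided by $L_\infty(s-1,\sigma)$ is entire, and it depends continuously on $\phi_j$, locally uniformly in $s$ \cite{GJ,J}. So $\mathcal Z_\infty(s)/L_\infty(s-1,\sigma)$ is holomorphic for $\Re s>1/3$.

Altogether, $\mathcal Z(s)$ is the entire function $L_\infty(s-1,\sigma)L(s-1,\sigma)$ times a function holomorphic for $\Re s>2/3$. Therefore $C=0$. \qed

\section{Imprimitive elements}\label{sec:imprimitive}

Formula \eqref{omega primitive} holds for primitive $A$ and $A'$, so we have to sieve out the others. We bound their contribution in terms of the variance at smaller scales. Fix $u\ge0$, write $[\,\cdot\,]_T$ for $\sum_Pu(\theta/T)(\,\cdot\,)$, the sum being over admissible $P$, and put
\begin{equation}\label{def V}
\mathcal V(F_1,F_2;T)=\Big[\sum_{d(R)=1}i(R)\,\mu_{R,\theta}(F_1)\overline{\mu_{R,\theta}(F_2)}\Big]_T .
\end{equation}
All such sums are empty for small $T$. For a smooth $F\in U_\pi$ let
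$$
M(R)=\sum_{R_\gen=R}\mu_\gen(F),\qquad M^+(R)=\sum_{R'\supset R}|M(R')| .
$$

\subsection{Separating the genera}

\begin{lemma}\label{hecke}
We have $\mu_\gen(F)\ll\disc(P)^\epsilon\sum_cc^2M^+(R^{(c)})$, the sum being over those $c\ge1$ for which $R_\gen=\Z+cR^{(c)}$ with $R^{(c)}$ an order.
\end{lemma}

\begin{proof}
Work at a prime $p\nmid\Delta$, with functions of a lattice $I$ as in \S\ref{sec:orders}. Let $\mathsf T^+$ and $\mathsf T^-$ be summation over the superlattices and the sublattices of index $p$. They are adjoint to Hecke operators on $X$. So applying $\mathsf T^\pm$ to a function $\phi$ multiplies $\sum_\gen\phi(\gen)\mu_\gen(F)$ by an eigenvalue of modulus at most $p^2+p+1$.

Let $1_R$ be the indicator of the $R$-stable lattices. If there are two classes with multiplier ring $R$, let $\varepsilon_R$ be $-1$ on the class of $R$, $+1$ on the dual class, and $0$ elsewhere. If there is only one class, let $\varepsilon_R=0$. We claim that for $R=\Z_p+pR'$,
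\begin{equation}\label{hecke relation}
(\mathsf T^+-\mathsf T^-)1_{R'}=\varepsilon_R-p\,\varepsilon_{R'} .
\end{equation}
Both sides vanish unless $I$ is $R$-stable. Suppose first that $I$ is not $R'$-stable. Then $pR'$ acts on $I/pI$ through a non-zero space $\mathcal N$ with $\mathcal N^2=0$. An $R'$-stable superlattice of index $p$ exists exactly when the image of $\mathcal N$ is a line. An $R'$-stable sublattice of index $p$ exists exactly when the kernel of $\mathcal N$ is a plane. Each is unique if it exists. If $\dim\mathcal N=1$, both exist. The case $\dim\mathcal N=2$ occurs precisely when the multiplier ring is $R$. Then only the sublattice exists if $I\cong R$, and only the superlattice otherwise.

Suppose next that $I$ is $R'$-stable. The left side is then the number of invariant lines in $I/pI$ minus the number of invariant planes. This is zero unless $R'$ acts through $\mathbb F_p[x,y]/(x,y)^2$. In that case it is $p$ for $I\cong R'$ and $-p$ for the dual. This proves \eqref{hecke relation}.

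By iteration, $\varepsilon_R=(\mathsf T^+-\mathsf T^-)\sum_{j\ge1}p^{j-1}1_{R^{(p^j)}}$. At a prime with two classes, the indicator of one of them is half the indicator of both, plus or minus $\frac12\varepsilon_R$. Multiplying out over these primes gives the lemma.
\end{proof}

\subsection{The tail of the sieve}

\begin{proposition}\label{tail}
Let $F_j\in U_{\pi_j}$ be smooth and let $\nu\ge8$. Suppose that $\mathcal V(F_j,F_j;T)\le K_j^2T^\nu$ for all $T>0$ and $j=1,2$. Then for all $n_1,n_2\ge1$,
$$
\Big[\sum_{d(\gen_1)=n_1}\sum_{d(\gen_2)=n_2}\omega(\gen_1,\gen_2)\,|\mu_{\gen_1}(F_1)\mu_{\gen_2}(F_2)|\Big]_T\ll\frac{K_1K_2\,T^{\nu+\epsilon}}{(n_1n_2)^{3/2}} .
$$
\end{proposition}

\begin{proof}
Take first $F=F_j$ and $K=K_j$. Cauchy's inequality and \eqref{count orders} show that for any function $z$ on orders,
\begin{equation}\label{CS}
\sum_Ri(R)\Big(\sum_{R'\supset R}|z(R')|\Big)^2\ll T^\epsilon\sum_{R'}d(R')\,i(R')\,|z(R')|^2 .
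\end{equation}
If $d(R)=1$, then $\mu_{R,\theta}(F)$ is the sum of the $M(R')$ over $R'\supset R$ with $d(R')=1$. The quotients $R'/R$ are cyclic, so M\"obius inversion gives $|M(R)|\le\sum_{R'}|\mu_{R',\theta}(F)|$. By \eqref{CS},
$$
\Big[\sum_{d(R)=1}i(R)|M(R)|^2\Big]_T\ll K^2T^{\nu+\epsilon}.
$$
If $d(R)=n$, we divide $\theta$ by $n$ in $R/\Z$. This leaves the measures unchanged, divides $i(R)$ by $n^3$, and replaces $T$ by $T/n$. Using \eqref{CS} again, we obtain
$$
\Big[\sum_Ri(R)M^+(R)^2\Big]_T\ll K^2T^\epsilon\sum_nn^4(T/n)^\nu\ll K^2T^{\nu+\epsilon}.
$$
In Lemma~\ref{hecke}, $\theta$ is divisible by $c$ in $R^{(c)}/\Z$, and $i(\gen)$ is $c$ times the index of $R^{(c)}$ relative to $\theta/c$. Hence $[\sum_{d(\gen)=1}i(\gen)|\mu_\gen(F)|^2]_T\ll K^2T^\epsilon\sum_cc^5(T/c)^\nu$. Rescaling once more gives
\begin{equation}\label{genus norm}
\Big[\sum_{d(\gen)=n}i(\gen)|\mu_\gen(F)|^2\Big]_T\ll K^2T^{\nu+\epsilon}n^{-5}.
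\end{equation}

Now fix $P$, and let $n_0=\gcd(n_1,n_2)$. The order $R=R_{\gen_1}\cap R_{\gen_2}$ has $d(R)=n_0$. Let $\Sigma_j(R)$ be the sum of $|\mu_\gen(F_j)|$ over the genera with $R_\gen\supset R$ and $d(\gen)=n_j$. By \eqref{omega bound}, the double sum in the proposition is
$$
\ll T^\epsilon\,\frac{n_1n_2}{n_0}\sum_{d(R)=n_0}i(R)\,\Sigma_1(R)\,\Sigma_2(R).
$$
Every order occurring in $\Sigma_j(R)$ contains the lattice obtained by adjoining $\theta/n_j$ to $R/\Z$, in which $R$ has index $n_j/n_0$. So in the proof of \eqref{CS} we gain a factor $n_0/n_j$, and
$$
\sum_{d(R)=n_0}i(R)\Sigma_j(R)^2\ll T^\epsilon n_0\sum_{d(\gen)=n_j}i(\gen)|\mu_\gen(F_j)|^2 .
$$
Cauchy's inequality and \eqref{genus norm} complete the proof.
\end{proof}

\section{Proof of the main Theorems}\label{sec:proof}

Since $i(R)^2=\disc(\theta)/\disc(R)$, we may replace $u$ by $u\disc^{-1/2}$ and prove instead that
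\begin{equation}\label{goal}
\mathcal V(F_1,F_2;T)=B(F_1,F_2)\,T^8\int_{\aaa^+}u\disc\,d\theta+O(T^{8-\delta}),
\end{equation}
with $B$ as in Theorem~\ref{main thm}. By linearity we may assume that $u\ge0$.

By the Dixmier--Malliavin theorem \cite{DM}, each $F_j$ is a finite sum of functions $\phi*F'=\int_G\phi(g)\,gF'\,dg$, with $\phi\in C_c^\infty(G)$ and $F'$ smooth of mean zero. The Sobolev norms of the components of $F'$ in \eqref{decomp} are summable. It is therefore enough to prove \eqref{goal} for $F_j=\phi_j*F_j'$ with $F_j'\in U_{\pi_j}$, provided that the error is $O(\|F_1'\|\|F_2'\|T^{8-\delta})$ for fixed $\phi_j$.

\subsection{The choice of weight}

Let $u_1=u$, and let $u_2\in C_c^\infty(\aaa^+)$ equal $1$ on the support of $u$. Define functions on $\g_\infty$, supported on matrices with distinct real eigenvalues, by
$$
w_j(g^{-1}\theta g)=u_j(\theta)\int_H\phi_j(hg)\,dh ,\qquad\theta\in\aaa^+ .
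$$
Put $w_\infty(A,A')=w_1(A)\overline{w_2(A')}$. For $p\mid\Delta$ let $w_p$ be the indicator of the integral pairs whose characteristic polynomial is irreducible modulo $p$. We form $\mathcal E(w)$ with the functions $F_1',F_2'$. Unfolding gives
\begin{equation}\label{E unfolded}
\mathcal E(w)=\Big[\sum_{d_1\mid d(\gen_1)}\ \sum_{d_2\mid d(\gen_2)}\omega(\gen_1,\gen_2)\,\mu_{\gen_1}(F_1)\overline{\mu_{\gen_2}(F_2)}\Big]_T .
\end{equation}
The Jacobian of $(g,\theta)\mapsto g^{-1}\theta g$ is $\disc(\theta)$, so
\begin{align*}
\mathcal B_\infty(w)&=\int_{\aaa^+}u\disc\,d\theta\int_H\int_G\int_G\phi_1(g)\overline{\phi_2(g')}\,\langle gF_1',hg'F_2'\rangle\,dg\,dg'\,dh\\
&=V(F_1,F_2)\int_{\aaa^+}u\disc\,d\theta .
\end{align*}
For $p\mid\Delta$ the residue field of $\OO_p$ has $p^3$ elements. Hence $\mathcal B_p(w)=3p^{-3}(1-p^{-2})$ if $\varphi_p$ is trivial, and $\mathcal B_p(w)=0$ otherwise. These factors turn $V$ into $V^{sym}$.

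\subsection{The sieve}

Multiply \eqref{E unfolded} by the M\"obius functions of $d_1$ and $d_2$, and sum. By \eqref{omega primitive} the result is $\mathcal V(F_1,F_2;T)$.

Suppose that $\mathcal V(F_j,F_j;T)\ll\|F_j'\|^2T^\nu$ for some $\nu\ge8$. This holds trivially with $\nu=12$. Fix $\delta_1>0$, small in terms of $\delta_0$. The terms with $d_1d_2>T^{\delta_1}$ contribute $O(\|F'_1\|\|F'_2\|T^{\nu-\delta_1/2+\epsilon})$ by Proposition~\ref{tail}. To the other terms we apply Proposition~\ref{E asymptotic}. The sum of their main terms \eqref{def B} can be completed with a power saving, because $E_p(0)\ll p^{-6/5}$ for $p\mid d_1d_2$. Using \eqref{Ep0}, we find that for an absolute $\delta>0$,
\begin{equation}\label{bootstrap}
\mathcal V(F_1,F_2;T)=B(F_1,F_2)\,T^8\int_{\aaa^+}u\disc\,d\theta+O\big(\|F_1'\|\|F_2'\|\,T^{\nu-\delta}\big).
\end{equation}
Here $B$ has the form given in Theorem~\ref{main thm}, with
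\begin{equation}\label{c pi}
c(\pi)=\prod_{p\mid\Delta}\frac{3(1-p^{-2})}{p^3}\ \prod_{p\nmid\Delta}\frac1{|L_p(1,\pi)|^2}\int_{G_p}\int_{\g_p}\omega_p^{\mathrm{pr}}(A,x^{-1}Ax)\varphi_p(x)\,dA\,dx ,
\end{equation}
where $\omega_p^{\mathrm{pr}}$ is the restriction of $\omega_p$ to primitive pairs.

Applying \eqref{bootstrap} with $F_1=F_2$ lets us replace $\nu$ by $\max(8,\nu-\delta)$. After finitely many steps $\nu=8$, and then \eqref{bootstrap} is \eqref{goal}.

\subsection{The Euler product}

It remains to bound $c(\pi)$. By Lemma~\ref{local zeta}, the factor at $p\nmid\Delta$ is $1+O(p^{-6/5})$, uniformly in $\pi$. So it suffices to bound each integral in \eqref{c pi} from below by a positive number depending only on $p$.

By the local form of \eqref{omega primitive}, on each conjugacy class in $\g_p$ the function $\omega_p^{\mathrm{pr}}(A,A')$ is a positive combination of products $\chi(A)\chi(A')$ of indicators. As in the computation of $\mathcal B_\infty$, each product contributes an integral $\int\langle\xi,t\xi\rangle\,dt$ over a maximal torus of $G_p$, where $\xi$ is a vector of $\pi_p$. This is the integral of an integrable positive definite function on an abelian group, so it is non-negative.

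We may therefore keep only those $A$ whose characteristic polynomial is irreducible modulo $p$. For them $x^{-1}Ax$ is integral only when $x\in\Q_p^\times\OO_p^\times$. Their contribution is thus their measure in $\g_p$, which is positive and independent of $\pi$. This completes the proof of Theorems~\ref{thm 1} and~\ref{main thm}. \qed

\end{document}
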